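\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\CC}{\mathbb C}
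\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\hq}{/\!\!/\!\!/}
\newcommand{\vertiii}[1]{|\!|\!|#1|\!|\!|}

\title[Quantization of the hyperk\"ahler structure]{Quantization of the hyperk\"ahler structure\\ on the moduli space of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We quantize the hyperk\"ahler structure on the moduli space of Higgs bundles over a compact Riemann surface. At level $k$ we take a hyperk\"ahler quotient of an open set in the cotangent bundle of the space of maps to a Grassmannian. The zeros of the moment map are holomorphic discs that are balanced along their boundary. We show that the resulting metrics are defined on open sets exhausting the moduli space, that they have Hitchin's holomorphic symplectic form, and that they converge to Hitchin's metric exponentially fast. In the coprime case the estimate is uniform for Higgs fields of size up to a multiple of $\sqrt k$. Balanced discs also produce connections that are exactly projectively flat, and these converge at the same rate to those of nonabelian Hodge theory.
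\end{abstract}

\maketitle

\section*{Introduction}

A moduli space of bundles is a quotient of an infinite dimensional space of connections, and it is also a quotient of a finite dimensional space of maps to a Grassmannian. Quantization compares the two as the degree of the maps grows. For vector bundles this comparison is due to Wang \cite{W1,W2}, following Donaldson \cite{D}. For Higgs bundles, Garcia-Fernandez, Keller and Ross \cite{GKR} introduced a notion of balanced metric and proved that limits of such metrics solve the Hitchin equation, up to a conformal change. Their construction is a K\"ahler quotient, so it involves only one of the complex structures on the moduli space. They asked whether the hyperk\"ahler structure and the integrable system can also be seen at finite level. We show here that they can, in Hitchin's original setting.

Let $X$ be a compact Riemann surface of genus at least two, with hyperbolic area form $\omega$ and area $V$. Let $\cM$ be the moduli space of stable Higgs bundles $(E,\phi)$ of rank $r$ and degree $d$ on $X$. By \cite{Hitchin,Simpson}, each of these has a hermitian metric whose Chern connection $D$ satisfies the \emph{Hitchin equation}
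$$\ii\Lambda\bigl(F_D+[\phi,\phi^*]\bigr)=\frac{2\pi d}{rV}\,\Id_E .$$
Equivalently, the connections
$$D_\lambda=D+\lambda^{-1}\phi+\lambda\phi^*,\qquad \lambda\in\CC^*,$$
all have constant central curvature. The $L^2$-metric on solutions is a hyperk\"ahler metric $g$ on $\cM$. We write $\Omega$ for its holomorphic symplectic form.

At level $k$, put $N=\chi(E\otimes K_X^k)$ and let $\mathbb G$ be the Grassmannian of $r$-dimensional quotients of $\CC^N$. A basis of $H^0(E\otimes K_X^k)$ gives a point of the space $\Map_k$ of holomorphic maps $X\to\mathbb G$. Integrating the Fubini-Study form over $X$ gives Wang's K\"ahler form $\Omega^{\Map}$ on this space. A local potential for it extends to a function $\cK(u,\overline{u'})$ of two nearby maps, holomorphic in $u$ and antiholomorphic in $u'$. For such maps we also let $P(u,u')(x)$ be the projection of $\CC^N$ with kernel $\ker u(x)$ and image $(\ker u'(x))^\perp$.

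Our idea is to replace a single balanced map by a disc of maps, which plays the part of the family $\db+\lambda\phi^*$.

\begin{definition*}
A holomorphic disc $\lambda\mapsto u_\lambda\in\Map_k$, $|\lambda|\le1$, is \emph{stationary} if the covector $\lambda\,\partial_1\cK(u_\lambda,\overline{u_{-\lambda}})$, defined for $|\lambda|=1$, extends holomorphically over the disc. It is \emph{balanced at level $k$} if in addition
$$\int_XP(u_\lambda,u_{-\lambda})\,\omega=\frac{rV}{N}\,\Id\qquad\text{for all }|\lambda|=1 .$$
\end{definition*}

Here $\partial_1$ is the derivative in the first variable. A constant disc is balanced precisely when its value is a balanced map in the sense of Wang.

In Section \ref{sec:discs} we show that small stationary discs are parameterized by an open set $\cZ_k\subset T^*\Map_k$, given by explicit inequalities. They are the twistor lines of a hyperk\"ahler metric on $\cZ_k$, which is the Feix--Kaledin metric of $\Omega^{\Map}$. The balanced discs are the zeros of the hyperk\"ahler moment map for the action of $PU_N$. None of these definitions refers to the Hitchin equation. The parameter space $Z_k$ of \cite{GKR} appears as the zero set of the complex moment map on $T^*\Map_k$.

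\subsection*{Statement of Results}

Let $\ell$ be the length of the shortest closed geodesic of $X$, and set
$$\delta_0=2\log\cosh(\ell/2).$$
We write $\cZ_k\hq PU_N$ for the part of the hyperk\"ahler quotient where the action is free.

\begin{customthm}{A}(Lemma \ref{lem:coprime}, Theorems \ref{thm:existence} and \ref{thm:metric})
Let $0<\delta<\delta_0$. For all large $k$ there is an open set $\cM_k\subset\cM$ with the following properties.
\begin{enumerate}
\item Every compact subset of $\cM$ lies in $\cM_k$ for large $k$. If $r$ and $d$ are coprime, then $\cM_k$ contains $\{\|\phi\|^2_{L^2}\le\epsilon' k\}$, where $\epsilon'>0$ is independent of $k$.
\item Every Higgs bundle in $\cM_k$ is the centre of a balanced disc. These discs define an open embedding
$$\cM_k\hookrightarrow\cZ_k\hq PU_N$$
that preserves the complex structure and the holomorphic symplectic form. So $\cM_k$ inherits a hyperk\"ahler metric $g_k$.
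\item At every point of $\cM_k$,
$$(1-e^{-\delta k})\,g\le g_k\le(1+e^{-\delta k})\,g .$$
On compact subsets of $\cM$, every derivative of $g_k-g$ is $O(e^{-\delta k})$.
\end{enumerate}
\end{customthm}

Since $\Omega$ is unchanged, the Hitchin map is a holomorphic Lagrangian fibration for every $g_k$. In the coprime case any given fibre lies in $\cM_k$ for large $k$. Thus the integrable system is present exactly at finite level.

On the locus $\phi=0$ the metric $g_k$ restricts to the K\"ahler quotient of $\Omega^{\Map}$. So Theorem A includes the statement that the balanced K\"ahler metrics on the moduli space of stable bundles converge exponentially fast to the $L^2$-metric.

The second result identifies the other complex structures of $g_k$. It is a quantization of the nonabelian Hodge correspondence.

\begin{customthm}{B}(Theorem \ref{thm:flat})
For $|\lambda|=1$, the balanced disc of a point of $\cM_k$ determines a connection $\nabla_{k,\lambda}$ on $E$ whose curvature is exactly $-\ii\frac{2\pi d}{rV}\,\omega\,\Id_E$. Its gauge class depends holomorphically on the point, for the complex structure of $g_k$ with twistor parameter $\lambda$. In a suitable gauge
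$$\sup_X|\nabla_{k,\lambda}-D_\lambda|\le e^{-\delta k}.$$
\end{customthm}

The proofs rest on two observations. First, in the supremum norm the manifolds $\Map_k$ have holomorphic charts whose size is independent of $k$. This allows the Feix--Kaledin metric to be constructed on a region of definite size, although the dimension tends to infinity. Second, the derivative of $\cK$ can be expressed through a connection that is read off from the Green kernel of $\db$. For the bundles $\db+\lambda\phi^*$, a Poincar\'e series shows that this connection is $D_\lambda$ up to an exponentially small error. The pole of $D_\lambda$ at $\lambda=0$ is then exactly the pole that the stationary condition allows.

\subsection*{Context and Comparison with other work}

The following table extends the dictionary of \cite{GKR}.

{\small
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|}
\hline
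\textbf{Finite level} & \textbf{Analytic}\\ \hline
$\cZ_k\subset T^*\Map_k$ & Pairs $(\db,\phi)$\\ \hline
$PU_N$ & Unitary gauge group\\ \hline
Complex moment map & $\db\phi$\\ \hline
Stationary disc & $\lambda\mapsto\db+\lambda\phi^*$\\ \hline
Balanced for all $|\lambda|=1$ & $D_\lambda$ projectively flat for all $\lambda$\\ \hline
$g_k$ and $\nabla_{k,\lambda}$ & $g$ and $D_\lambda$\\ \hline
\end{tabular}
\end{center}}

\medskip
The results of \cite{W2,GR,GKR} concern hermitian metrics on one bundle at a time, and not the metric on the moduli space. Convergence of finite dimensional quotient metrics to an $L^2$-metric was proposed, for Calabi-Yau moduli, by Keller and Lukic \cite{KL}. We are not aware of an earlier hyperk\"ahler quantization. In genus zero, hyperpolygon spaces are known to arise as rescaled limits of parabolic Hitchin spaces \cite{FY,HHM}. That limit runs in the opposite direction to ours.

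Feix \cite{Feix} and Kaledin \cite{Kaledin} construct a hyperk\"ahler metric on an unspecified neighbourhood of the zero section of the cotangent bundle of any real analytic K\"ahler manifold. Abasheva \cite{Ab} studies it for quotients of a vector space. The description of its twistor lines by discs comes from projective superspace \cite{GK}, and we borrow the word ``stationary'' from Lempert \cite{Lempert}. What we add to this is an estimate that is uniform in the dimension. The link between Szeg\H o kernels and connections is found in \cite{Fay,BB}. The Poincar\'e series for the Bergman kernel is classical; see \cite{Berman,Sun} for its exponentially small remainder and its form as a sum over geodesics. Our passage from an approximate to an exact zero of the moment map follows the strategy of \cite{D}.

We use the existence of solutions to the Hitchin equation throughout. We do not claim that $g_k$ extends to all of $\cM$, and we prove uniqueness of balanced discs only near those that we construct. The use of the hyperbolic metric is essential for our proof of the exponential rate.

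\section{Notation and Preliminaries}

\subsection{Preliminaries on Higgs Bundles}\label{sec:higgs}

Fix a smooth hermitian bundle $E$ of rank $r$ and degree $d$. The hyperbolic metric on $K_X$ has curvature $-\ii\omega$. We put $E_k=E\otimes K_X^k$ and
$$\tau=k+\frac{2\pi d}{rV},\qquad c=\frac{2\tau-1}{4\pi},\qquad N=rcV .$$
The last number is $\chi(E_k)$. The level $k$ is always large. The letter $C$ denotes constants that depend only on $X$, $r$, $d$ and the number of derivatives being estimated.

A hyperk\"ahler structure is encoded by the forms
$$\Omega_\lambda=\Omega+2\ii\lambda\,\omega_I+\lambda^2\overline\Omega .$$
Each is holomorphic symplectic for a complex structure $I_\lambda$, with $I_0=I$ and with $I_{-\lambda}=-I_\lambda$ when $|\lambda|=1$. We put $J=I_1$. The pointwise model has metric $|dz|^2+|dp|^2$ and $\Omega_\lambda=d(p+\lambda\bar z)\wedge d(z-\lambda\bar p)$. In this model one checks that
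\begin{equation}\label{eq:gJ}
g(v,v)=-\operatorname{Im}\Omega(v,Jv),\qquad |\operatorname{Im}\Omega(v,v')|\le|v|_g|v'|_g .
\end{equation}

A point $m\in\cM$ is represented by an irreducible solution $(D,\phi)$ of the Hitchin equation on $E$, with $D=\partial+\db$ and $\db\phi=0$. We write
$$D_\lambda=\partial_\lambda+\db_\lambda,\qquad\partial_\lambda=\partial+\lambda^{-1}\phi,\qquad\db_\lambda=\db+\lambda\phi^*,$$
and use the same symbols on $E_k$, where $\ii F_{D_\lambda}=\tau\omega\,\Id$. For $|\lambda|=1$ the connections $D_\lambda$ and $D_{-\lambda}$ are adjoint to one another.

A tangent vector $v\in T_m\cM$ is represented by the variation $(\alpha,\dot\phi)$ of $(\db,\phi)$ that solves the linearized equations and is orthogonal to the gauge orbit. Hitchin's structure \cite{Hitchin} is given by
$$g(v,v)=\frac{\ii}{2\pi}\int_X\tr(\alpha^*\wedge\alpha+\dot\phi\wedge\dot\phi^*),\qquad
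\Omega=d\vartheta,\quad\vartheta(v)=\frac1{2\pi\ii}\int_X\tr(\phi\wedge\alpha).$$
This is the model above with $z=\alpha$ and $\bar p=-\dot\phi^*$. In particular the variation $v\mapsto\dot D_1(v)$ is complex linear for $J$.

We measure irreducibility by
$$\nu(m)=\inf\Bigl\{\frac{\|D_1f\|_{L^2}}{\|f\|_{L^2}}:\ 0\ne f\in C^\infty(\End E),\ \int_X\tr f\,\omega=0\Bigr\}.$$
This is a positive continuous function on $\cM$.

\begin{lemma}\label{lem:coprime}
We have $\sup|\phi|\le C\|\phi\|_{L^2}$. If $r$ and $d$ are coprime, then $\nu\ge e^{-C(1+\sup|\phi|)}$.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula and the Hitchin equation give $\Delta|\phi|^2\ge-C|\phi|^2$. The mean value inequality then proves the first claim.

For the second, let $Q$ stand for any quantity of the form $e^{C(1+\sup|\phi|)}$. Trivialize the flat bundle $(\End E,D_1)$ on the universal cover by parallel transport of a unitary frame. The standard generators of $\pi_1(X)$ act by conjugation by matrices $A_i\in SL_r$ with $|A_i|\le Q$. Their product of commutators is a primitive $r$-th root of unity.

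Every tuple satisfying this relation is irreducible. So the linear map $f_0\mapsto(A_if_0A_i^{-1}-f_0)_i$ is injective on $\mathfrak{sl}_r$ at every point of the affine variety of such tuples. By the Nullstellensatz its maximal minors generate the unit ideal. Hence it has a left inverse that is polynomial in the $A_i$, and so has norm at most $Q$.

Fix a ball containing a fundamental domain and its translates by the generators. On this ball the metric of $\End E$ is within a factor $Q$ of the constant metric. The Poincar\'e inequality gives a constant matrix $f_0$ with $\|f-f_0\|_{L^2}\le Q\|D_1f\|_{L^2}$ there. Equivariance of $f$ and the condition on its trace give
$$|A_if_0A_i^{-1}-f_0|+|\tr f_0|\le Q\|D_1f\|_{L^2}.$$
So $|f_0|$, and hence $\|f\|_{L^2}$, is at most $Q\|D_1f\|_{L^2}$.
\end{proof}

\subsection{Estimates for the $\db$-operator}

We will need the following standard estimates for bundles whose rank grows with $k$, so we include a proof that does not see the rank.

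\begin{lemma}\label{lem:green}
Let $\cW$ be a hermitian holomorphic bundle on $X$, of any rank, with $k/2\le\ii\Lambda F\le4k$. Then $H^1(\cW)=0$. Put $G=\db^*(\db\,\db^*)^{-1}$, and let $\Pi=1-G\db$ be the orthogonal projection to $H^0(\cW)$. Then $\sqrt k\,G$, $\sqrt k\,G^*$ and $\Pi$ have norm at most $C$, both on $L^2$ and on $L^\infty$. Also $\|s\|_\infty\le C\sqrt k\,\|s\|_{L^2}$ for holomorphic $s$.
\end{lemma}

\begin{proof}
The Bochner--Kodaira formula gives $\|\db^*w\|^2\ge\frac k4\|w\|^2$ for $(0,1)$-forms $w$. This proves the vanishing and the $L^2$ bounds.

Let $\psi=-b\sqrt k\operatorname{dist}(x,\cdot)$, with $b$ a small constant. Then
$$\operatorname{Re}\langle\db^*w,\db^*(e^{2\psi}w)\rangle\ge\|\db^*(e^\psi w)\|^2-b^2k\|e^\psi w\|^2\ge\tfrac34\|\db^*(e^\psi w)\|^2 .$$
So if $\db\,\db^*w=\alpha+\db f$, then
\begin{equation}\label{eq:agmon}
\sqrt k\,\|e^\psi w\|+\|e^\psi\db^*w\|\le C\bigl(k^{-1/2}\|e^\psi\alpha\|+\|e^\psi f\|\bigr).
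\end{equation}
For $f=0$ we have $\db^*w=G\alpha$. For $\alpha=0$ we have $w=G^*f$ and $\db^*w=f-\Pi f$. Note also that $\|e^\psi\|_{L^2}\le Ck^{-1/2}$.

On a ball of radius $\rho$, the connection matrix in a radial unitary gauge has operator norm at most $Ck\rho$. The Cauchy--Pompeiu formula therefore gives
$$\|s\|_\infty\le C\rho^{-1}\sup_x\|s\|_{L^2(B(x,\rho))}+C\rho\|\db s\|_\infty+Ck\rho^2\|s\|_\infty .$$
The same holds for $(0,1)$-forms, with $\db^*$ in place of $\db$. Take $\rho$ to be a small multiple of $k^{-1/2}$ and absorb the last term. This proves the final claim. Applying it to $G\alpha$, then $\Pi f$, then $G^*f$, and using \eqref{eq:agmon}, gives the $L^\infty$ bounds.
\end{proof}

\subsection{The connection defined by a projection}\label{sec:szego}

Let $\mathcal E$ be a holomorphic bundle on $X$ with $H^1(\mathcal E)=0$. Let $\Pi$ be a projection of $C^\infty(\mathcal E)$ onto $H^0(\mathcal E)$, not necessarily orthogonal, with a smooth kernel:
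$$(\Pi s)(y)=\int_X\Pi(y,x)s(x)\,\omega(x).$$
Let $G_\Pi$ be the right inverse of $\db$ with $\Pi G_\Pi=0$. Write $(G_\Pi\alpha)(y)=\int_XG_\Pi(y,x)\wedge\alpha(x)$.

Choose a local coordinate and a holomorphic frame, with Cauchy operator $\mathcal C$. Let $\chi$ be a cutoff function equal to $1$ near the support of $\alpha$. Then
\begin{equation}\label{eq:parametrix}
G_\Pi\alpha=(1-\Pi)(\chi\,\mathcal C\alpha)-G_\Pi(\db\chi\cdot\mathcal C\alpha).
\end{equation}
It follows that near the diagonal
$$G_\Pi(y,x)=\frac1{2\pi\ii}\Bigl(\frac1{x-y}+A(y,x)\Bigr)dx,$$
where $A$ is smooth, and holomorphic in $y$.

Under a change of frame, $A(x,x)\,dx$ transforms as a connection form. If the coordinate is changed to $f(x)$, it changes by $-\frac{f''}{2f'}dx$. So it defines a connection on $\mathcal E\otimes K_X^{-1/2}$, for any local square root of $K_X$. Tensoring with the Chern connection of $K_X^{1/2}$ gives a connection
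$$\nabla^\Pi=\partial^\Pi+\db$$
on $\mathcal E$. By \eqref{eq:parametrix} it depends holomorphically on $(\db,\Pi)$.

\begin{lemma}\label{lem:szego}
\begin{enumerate}
\item The curvature of $\nabla^\Pi$ satisfies $\ii F=\bigl(2\pi\,\Pi(x,x)+\frac12\bigr)\omega$.
\item If $\Pi^0$ is another such projection, then $\Pi G_{\Pi^0}$ has a smooth kernel. Its restriction to the diagonal is $\frac1{2\pi\ii}(\partial^{\Pi^0}-\partial^\Pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating by parts in $G_\Pi\db=1-\Pi$ gives
$$\db_x\bigl(A(y,x)dx\bigr)=-2\pi\ii\,\Pi(y,x)\,\omega .$$
Since $A$ is holomorphic in $y$, we may set $y=x$. Adding the curvature of $K_X^{1/2}$ proves (1). For (2), observe that $\Pi G_{\Pi^0}=G_{\Pi^0}-G_\Pi$.
\end{proof}

\subsection{Poincar\'e series}

Suppose that $\sup|\phi|\le\sqrt k$ and $|\lambda|=1$. For a geodesic segment $\gamma$ of length $|\gamma|$, let $T_\gamma$ be parallel transport along $\gamma$ for $D_\lambda$ on $E_k$. Then $|T_\gamma|\le e^{C\sqrt k|\gamma|}$. We define
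\begin{equation}\label{eq:poincare}
\Pi_\lambda(y,x)=c\sum_{\gamma\colon x\to y}\cosh(|\gamma|/2)^{-2\tau}\,T_\gamma .
\end{equation}
At most $Ce^t$ segments from $x$ to $y$ have length at most $t$. By convexity, $2\log\cosh(t/2)\ge\delta_0t/\ell$ for $t\ge\ell$. Hence the series converges, and
\begin{equation}\label{eq:tail}
\sum_{|\gamma|\ge\ell}\cosh(|\gamma|/2)^{-2\tau}e^{C\sqrt k|\gamma|}\le e^{-\delta_0k+C'\sqrt k}.
\end{equation}

\begin{lemma}\label{lem:poincare}
The operator $\Pi_\lambda$ is a projection onto $\ker\db_\lambda$, and $\Pi_\lambda^*=\Pi_{-\lambda}$. If $\db_\lambda$ is surjective, then at each $x\in X$
\begin{equation}\label{eq:loops}
\partial^{\Pi_\lambda}-\partial_\lambda=\sum_\gamma\cosh(|\gamma|/2)^{-2\tau}\,T_\gamma\otimes\theta_\gamma .
\end{equation}
The sum is over the nonconstant geodesic loops at $x$. The covectors $\theta_\gamma$ depend only on $\gamma$, and $|\theta_\gamma|\le C$.
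\end{lemma}

\begin{proof}
Identify the universal cover with the disc $|w|<1$, with $x$ at the origin. There $D_\lambda$ is isomorphic to $r$ copies of the standard connection of curvature $-\ii\tau\omega$. To a section $s$ associate the function
$$f(w)=(1-|w|^2)^{-\tau}\,T_{w\to0}\,s(w).$$
Then $s$ is holomorphic if and only if $f$ is, and $D_\lambda s=df$ at the origin. We have $1-|w|^2=\cosh(\operatorname{dist}(0,w)/2)^{-2}$. So each term of \eqref{eq:poincare} is holomorphic in $y$, and unfolding the sum gives
$$(\Pi_\lambda s)(x)=c\int(1-|w|^2)^{2\tau}f\,\omega .$$
Moreover
$$c\int_{|w|>t}(1-|w|^2)^{2\tau}\omega=(1-t^2)^{2\tau-1}.$$
By the mean value property, $\Pi_\lambda s=s$ for holomorphic $s$. The formula for the adjoint holds because $D_\lambda$ and $D_{-\lambda}$ are adjoint.

Now take $s=2\pi\ii\,G_{\Pi_\lambda}(\cdot,x)$, so that $\Pi_\lambda s=0$. The function $f$ is meromorphic, with simple poles at the lifts of $x$. The Chern connection form of $K_X$ vanishes at the origin. Hence the constant term $f_0$ of the Laurent series of $f$ at $0$ is the left hand side of \eqref{eq:loops}. At the lift $w_\gamma\ne0$ that corresponds to a loop $\gamma$, the residue is
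$$R_\gamma=-(1-|w_\gamma|^2)^{-\tau}\,T_\gamma\otimes dw|_{w_\gamma}.$$
The mean of $f$ over $|w|=t$ is $f_0+\sum_{|w_\gamma|<t}R_\gamma/w_\gamma$. Integrating in $t$ gives
$$0=f_0+\sum_\gamma(1-|w_\gamma|^2)^{2\tau-1}R_\gamma/w_\gamma .$$
This is \eqref{eq:loops} with $\theta_\gamma=w_\gamma^{-1}(1-|w_\gamma|^2)^{-1}dw|_{w_\gamma}$. The norm of this covector is at most $C/|w_\gamma|\le C\coth(\ell/2)$.
\end{proof}

\section{Balanced Discs: definition and reformulation}\label{sec:discs}

\subsection{Parameter Spaces}

Let $0\to\cS\to\CC^N\to\cU\to0$ be the universal sequence on $\mathbb G$. We let $\Map=\Map_k$ be the complex manifold of holomorphic maps $u\colon X\to\mathbb G$ with $\deg u^*\cU=\deg E_k$ and $H^1(u^*T\mathbb G)=0$. The form $\Omega^{\Map}$ is the K\"ahler form of the metric
$$\|\dot u\|_2^2=c\int_X|\dot u|^2\,\omega,\qquad\dot u\in T_u\Map=H^0(u^*\Hom(\cS,\cU)),$$
where $|\cdot|$ is the Hilbert--Schmidt norm. We represent $u$ by a smooth surjection $q\colon X\times\CC^N\to E_k$ with holomorphic kernel. This determines a holomorphic structure on $E_k$ for which $\db q=0$. The group $GL_N$ acts on the right of $q$, and we write $Y_\xi$ for the vector field generated by $\xi\in\mathfrak{gl}_N$.

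Consider the open set where $H^1(E_k)=0$ and $q$ identifies $\CC^N$ with $H^0(E_k)$. There we have an exact sequence
$$\mathfrak{gl}_N\to T_u\Map\to H^1(\End E)\to0 .$$
The second map sends a variation $\dot q$ to the class of the unique $(0,1)$-form $a$ with $\db\dot q+aq=0$. A Higgs field $\phi$ defines the covector
\begin{equation}\label{eq:covector}
\dot q\mapsto\frac1{2\pi\ii}\int_X\tr(\phi\wedge a).
\end{equation}
By Serre duality these are exactly the covectors that annihilate the orbit.

Thus the space $Z_k$ of pairs $(u,\phi)$ is the zero set, over this open set, of the complex moment map
$$\tr(\xi\mu_\CC)=p(Y_\xi),\qquad p\in T^*\Map .$$
On the stable locus, $Z_k$ is a principal $PGL_N$-bundle over an open subset of $\cM$ (see \cite{Nitsure}). By \eqref{eq:covector}, the Liouville form of $T^*\Map$ restricts to the pullback of $\vartheta$. So the reduced holomorphic symplectic form is $\Omega$.

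\subsection{Charts of uniform size}

\begin{definition}
A map $u_0\in\Map$ is \emph{regular} if the Fubini-Study metric on $u_0^*\cU$ satisfies $k/2\le\ii\Lambda F\le2k$.
\end{definition}

Fix a regular $u_0$. We write $\cS$ and $\cU$ also for their pullbacks to $X$, and identify $\cU$ with $\cS^\perp$. The second fundamental form $\beta\in\Omega^{0,1}(\Hom(\cU,\cS))$ satisfies $|\beta|\le C\sqrt k$. The bundle $\cW=\Hom(\cS,\cU)$ has $k/2\le\ii\Lambda F\le4k$, so Lemma \ref{lem:green} applies to it. Put $H=H^0(\cW)$ and let $\Pi_H$ be the orthogonal projection to $H$. We identify $H^*$ with $\overline H$ using $\|\cdot\|_2$, so that covectors also have a supremum norm.

A section $\eta$ of $\cW$ defines a surjection $q_\eta=\pr_\cU+\eta\pr_\cS$, whose kernel is $\{s-\eta s:s\in\cS\}$. This kernel is holomorphic if and only if
\begin{equation}\label{eq:MC}
\db\eta+\eta\beta\eta=0 .
\end{equation}

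\begin{lemma}\label{lem:chart}
There is an $\epsilon_0>0$, independent of $k$ and $u_0$, with the following properties.
\begin{enumerate}
\item For $z\in H$ with $\|z\|_\infty<\epsilon_0$, the equation $\eta=z-G(\eta\beta\eta)$ has a unique solution $\eta(z)$ with $\|\eta\|_\infty\le2\epsilon_0$. The map $z\mapsto q_{\eta(z)}$ is a holomorphic chart of $\Map$, with inverse $\eta\mapsto\Pi_H\eta$. It contains all solutions of \eqref{eq:MC} with $\|\eta\|_\infty<\epsilon_0/C$.
\item The function
$$\cK(z,\overline{z'})=c\int_X\log\det\bigl(1+\eta(z)\eta(z')^*\bigr)\,\omega$$
is holomorphic, and $\frac{\ii}2\partial\db\cK(z,\bar z)=\Omega^{\Map}$.
\item Write $\partial_1\cK(z,\overline{z'})=\overline{z'}+\cR(z,\overline{z'})$ and $\rho=\|z\|_\infty+\|z'\|_\infty$. In the supremum norm, $\|\cR\|\le C\rho^2$ and the higher derivatives of $\cR$ are bounded by $C$. The operator norm of $d\cR$ is at most $C\rho$, both for $\|\cdot\|_\infty$ and for $\|\cdot\|_2$.
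\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:green}, the bilinear map $(\eta,\eta')\mapsto G(\eta\beta\eta')$ has norm at most $C$ on $L^\infty$. So (1) follows from the contraction principle and the identity $\eta=\Pi_H\eta+G\db\eta$. Statement (2) is the integral over $X$ of the usual formula for the Fubini-Study potential.

For (3), put $L_z\dot\eta=\dot\eta\beta\eta(z)+\eta(z)\beta\dot\eta$. This is a pointwise operator of norm at most $C\sqrt k\rho$, and $d\eta=(1+GL_z)^{-1}$. Differentiating $\cK$ shows that $\partial_1\cK$ is the inner product with
$$\Pi_H(1+L_z^*G^*)^{-1}\Bigl[\bigl(1+\eta(z')\eta(z)^*\bigr)^{-1}\eta(z')\Bigr].$$
By Lemma \ref{lem:green} this is $z'+O(\rho^2)$ in $L^\infty$. After shrinking $\epsilon_0$, the Cauchy estimates give the bounds on derivatives in the supremum norm.

Finally, differentiate the displayed expression. In each term of $d\cR$ the variation is acted on only by $\Pi_H$, $\sqrt k\,G$, $\sqrt k\,G^*$ and bounded pointwise multiplications. At least one of these multiplications has size $O(\rho)$. All these operators are bounded on $L^2$, which gives the last estimate.
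\end{proof}

\subsection{Hyperk\"ahler structure on $\cZ_k$}

For a function on the unit circle with values in $(H,\|\cdot\|_\infty)$, let $\vertiii\cdot$ be its H\"older norm of exponent $1/2$. Let $[\,\cdot\,]_+$ be the projection to the strictly positive Fourier modes. By Privalov's theorem, applied to linear functionals, this projection is bounded on the H\"older space with values in any normed space, with a universal constant.

In the chart, a holomorphic disc $z(\lambda)$ is stationary if
\begin{equation}\label{eq:stationary}
p(\lambda):=\lambda\,\partial_1\cK\bigl(z(\lambda),\overline{z(-\lambda)}\bigr),\qquad|\lambda|=1,
\end{equation}
extends holomorphically to the disc. Its \emph{centre} is $(z(0),p(0))\in T^*\Map$. Adding $f(z)+\overline{f(z')}$ to $\cK$ adds $\lambda\,df$ to $p$. So the stationary condition, the centre, and the forms $dp(\lambda)\wedge dz(\lambda)$ on a family of discs do not depend on the coordinates or on the potential.

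For a small constant $\epsilon_1$ we set
$$\cB(u_0)=\{(z_0,p_0):\|z_0\|_\infty<\epsilon_1,\ \|p_0\|_\infty<\epsilon_1\},\qquad\cZ_k=\bigcup_{u_0\text{ regular}}\cB(u_0).$$
This is an open subset of $T^*\Map$. It is invariant under $U_N$ and under rotation of the fibres.

\begin{proposition}\label{prop:hk}
There is an $\epsilon_1>0$, independent of $k$ and $u_0$, for which the following hold.
\begin{enumerate}
\item Each $\sigma=(z_0,p_0)\in\cB(u_0)$ is the centre of a unique stationary disc $z_\sigma$ with $\vertiii{z_\sigma}\le8\epsilon_1$. As a disc in $\Map$ it does not depend on $u_0$.
\item The forms $\Omega_\lambda=dp_\sigma(\lambda)\wedge dz_\sigma(\lambda)$ define a hyperk\"ahler structure on $\cZ_k$. It is invariant under $U_N$, and its metric is invariant under rotation. The form $\Omega_0$ is the canonical one, and $\omega_I$ restricts to $\Omega^{\Map}$ on the zero section.
\item On $\cB(u_0)$ the metric is within a factor $1+C\epsilon_1$ of $\|dz_0\|_2^2+\|dp_0\|_2^2$.
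\item For $|\lambda|=1$, the map $\sigma\mapsto\bigl(z_\sigma(\lambda),\overline{z_\sigma(-\lambda)}\bigr)$ is holomorphic for $I_\lambda$. In the supremum norm its derivative is invertible, with inverse bounded by $C$, and its first two derivatives are bounded by $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\cR_z(\lambda)=\cR(z(\lambda),\overline{z(-\lambda)})$. Conjugating \eqref{eq:stationary} and replacing $\lambda$ by $-\lambda$ gives
$$-\lambda\overline{p(-\lambda)}=z(\lambda)+\overline{\cR_z(-\lambda)} .$$
So $z$ is stationary with centre $(z_0,p_0)$ if and only if
\begin{equation}\label{eq:fixed}
z(\lambda)=z_0-\lambda\bar p_0-\bigl[\,\overline{\cR_z(-\lambda)}\,\bigr]_+ .
\end{equation}
By Lemma \ref{lem:chart}, the last term has Lipschitz constant $C\epsilon_1$ on the ball $\vertiii z\le8\epsilon_1$. Hence there is a unique solution in this ball. It is real analytic in $\sigma$, with bounded derivatives. Differentiating \eqref{eq:fixed} gives
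\begin{equation}\label{eq:lin}
\dot z(\lambda)=\dot z_0-\lambda\overline{\dot p_0}+O(\epsilon_1)\bigl(\|\dot z_0\|+\|\dot p_0\|\bigr).
\end{equation}
This holds for $\vertiii\cdot$, with supremum norms on the right. It also holds in $L^2(S^1;H)$, with the norms $\|\cdot\|_2$ on the right.

The forms $\Omega_\lambda$ are closed and depend holomorphically on $\lambda$ in the disc. On the circle, $\lambda^{-1}\Omega_\lambda$ is the pullback of
$$\varpi=\sum\cK_{i\bar j}\,d\overline{z'_j}\wedge dz_i$$
by the map in (4). Since $\overline{\cK(z,\overline{z'})}=\cK(z',\bar z)$, the conjugate of this pullback at $\lambda$ is minus the pullback at $-\lambda$. Comparing Fourier coefficients, we find
$$\Omega_\lambda=\Omega_0+2\ii\lambda\,\omega_I+\lambda^2\overline{\Omega_0}$$
for a real closed form $\omega_I$. Now $2\ii\omega_I$ is the mean over the circle of the pullbacks of $\varpi$. By Lemma \ref{lem:chart}(3) and \eqref{eq:lin}, $\omega_I$ is within $C\epsilon_1$ of the flat K\"ahler form in (3).

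Each $\Omega_\lambda$ has rank at most $2\dim H$, which is the rank of $\Omega_0$. Write it as a block matrix for the splitting into $(1,0)$ and $(0,1)$ vectors. For small $\lambda$ the first block is invertible, so its Schur complement vanishes. At order $\lambda$ this says that $\omega_I$ has type $(1,1)$. At order $\lambda^2$ it says that the endomorphisms relating $\omega_I$, $\operatorname{Re}\Omega_0$ and $\operatorname{Im}\Omega_0$ satisfy the quaternion relations. As $\omega_I$ is positive and the three forms are closed, the structure is hyperk\"ahler by \cite[Lemma 6.8]{Hitchin}; compare \cite[Theorem 3.3]{HKLR}.

The $(1,0)$-forms of $I_\lambda$ are spanned by $dz_\sigma(\lambda)$ and $dp_\sigma(\lambda)$. Together with $I_{-\lambda}=-I_\lambda$ and \eqref{eq:lin}, this proves (4).

It remains to compare two charts. If $p_0=0$, the disc is constant. So near the zero section the discs from the two charts agree, by uniqueness. The intersection $\cB(u_0)\cap\cB(u_0')$ meets each cotangent space in a convex set containing $0$, or not at all. By analyticity the discs and the forms agree on the whole intersection. The construction commutes with $U_N$ and with rotation of $\lambda$, which gives the invariance. On the constant discs, $\varpi$ pulls back to $2\ii\,\Omega^{\Map}$.
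\end{proof}

The properties in (2) are those that characterize the Feix--Kaledin metric \cite{Feix,Kaledin}, but we shall not need this fact.

\subsection{The balanced condition as a moment map}

If $q,q'$ represent $u,u'$, then $P(u,u')=q'^*(qq'^*)^{-1}q$. For $\sigma\in\cZ_k$ with disc $u_\lambda$, and $|\lambda|=1$, put
$$M_\lambda(\sigma)=c\int_XP(u_\lambda,u_{-\lambda})\,\omega-\Id .$$
This matrix is trace-free, and the disc is balanced if and only if $M_\lambda=0$ for all $\lambda$.

\begin{proposition}\label{prop:moment}
We have $M_\lambda=\lambda^{-1}\mu_\CC+\mu_\RR-\lambda\mu_\CC^*$, where $\mu_\RR$ is hermitian. Up to constant factors, $(\mu_\RR,\mu_\CC)$ is a hyperk\"ahler moment map for $PU_N$. For hermitian $\xi$,
\begin{equation}\label{eq:convex}
\frac d{dt}\tr\bigl(\xi\,\mu_\RR(\sigma e^{t\xi})\bigr)=2|Y_\xi|^2 .
\end{equation}
\end{proposition}

\begin{proof}
In a chart write $q_\eta\xi=f_\xi\,q_\eta+\dot\eta\pr_\cS$, where $f_\xi=q_\eta\xi|_\cU$. Then $\dot\eta$ represents $Y_\xi$, and
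$$\partial_1\cK(Y_\xi)=c\int_X\tr(\xi P)\,\omega-c\int_X\tr f_\xi\,\omega .$$
The last term is a holomorphic function of $z$ alone. So by \eqref{eq:stationary}, $\lambda M_\lambda$ extends holomorphically to the disc, with value $\mu_\CC$ at the origin. Since $M_\lambda^*=M_{-\lambda}$, it has the stated form.

On the diagonal $u=u'$, the matrix $c\int P\omega-\Id$ is Wang's moment map for $\Omega^{\Map}$. There \eqref{eq:convex} follows from the identity $\dot P=\xi P+P\xi-2P\xi P$. The moment map identity for $\varpi$ is holomorphic in $(z,\overline{z'})$, so it continues to hold off the diagonal. Pulling it back shows that $M_\lambda$ is a moment map for $\lambda^{-1}\Omega_\lambda$, with the same normalization. Now compare Fourier coefficients.
\end{proof}

\section{Balanced Discs and the Hitchin Equation}

Fix $0<\delta<\delta_0$. Choose $\epsilon>0$ small compared with $\epsilon_1$, and such that $9\epsilon<\delta_0-\delta$. We define
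$$\cM_k=\bigl\{m\in\cM:\ \sup|\phi|<\epsilon\sqrt k,\ \ \nu(m)>e^{-\epsilon k}\bigr\}.$$
Part (1) of Theorem A then follows from Lemma \ref{lem:coprime}.

In this section $m\in\cM_k$, and all estimates are uniform in $m$. We call a quantity \emph{tame} if it is $O(k^C)$. We call it \emph{negligible} if it is $O(e^{-\delta'k})$ for every $\delta'<\delta_0$. Functions of $\lambda\in S^1$ are measured in the H\"older norm. The two norms on $H$, and the usual norms on $N\times N$ matrices, differ by tame factors.

We also need to vary $m$. Consider a path of solutions through $(D,\phi)$ whose velocity is a unit vector $(\alpha,\dot\phi)$ as in Section \ref{sec:higgs}. An estimate holds \emph{to first order} if it also holds for the derivative at $t=0$ along every such path.

Rescale a ball of radius $k^{-1/2}$ to unit size. The Higgs field then has size at most $\epsilon$, and the curvature of $E$ has size $O(\epsilon^2)$. By Uhlenbeck's gauge theorem \cite{Uhlenbeck} and elliptic regularity, there is a gauge in which the rescaled connection on $E_k$ is bounded in every $C^j$. In this gauge the rescaled Higgs field is $O(\epsilon)$ in every $C^j$. Consequently all derivatives of $(\alpha,\dot\phi)$ are tame, and
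\begin{equation}\label{eq:local}
|\nabla^js(x)|\le Ck^{(j+1)/2}\|s\|_{L^2}\qquad\text{if }\db_\lambda s=0,\ |\lambda|\le1/\epsilon .
\end{equation}

Differentiating $T_\gamma$ in $\lambda$ or in $t$ costs a factor $k^C(1+|\gamma|)$ in its bound. A covariant derivative in $x$ or $y$ of a term of \eqref{eq:poincare} costs a factor $Ck$. So by \eqref{eq:tail} and Lemma \ref{lem:poincare}, the quantities
\begin{equation}\label{eq:negl}
B_\lambda-c\,\Id,\qquad D_\lambda B_\lambda,\qquad\partial^{\Pi_\lambda}-\partial_\lambda
\end{equation}
are negligible to first order, where $B_\lambda(x)=\Pi_\lambda(x,x)$ is the Bergman function. The surjectivity of $\db_\lambda$, which is needed for the last of these, is part of the next lemma.

\subsection{The disc of a solution}

A linear map $S\colon\CC^N\to C^\infty(E_k)$ can be evaluated at $x\in X$. We write $S^*$ for its adjoint with respect to $L^2(\omega)$, and $S(x)^*$ for the pointwise adjoint.

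\begin{lemma}\label{lem:frame}
For $|\lambda|\le1$ the operator $\db_\lambda$ is surjective. There are isomorphisms $S_\lambda\colon\CC^N\to\ker\db_\lambda$, holomorphic in $\lambda$, such that for $|\lambda|=1$
\begin{equation}\label{eq:dual}
S_{-\lambda}^*S_\lambda=\Id,\qquad S_\lambda S_{-\lambda}^*=\Pi_\lambda .
\end{equation}
The construction is canonical up to a constant element of $U_N$, and is locally smooth in $(D,\phi)$. The maps $S_\lambda$ and their derivatives in $x$ are tame to first order. In operator norm,
\begin{equation}\label{eq:close}
(S_\lambda-S_0)(x)=O(\epsilon\sqrt k),\qquad\partial(S_\lambda-S_0)(x)=O(\epsilon k).
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the operator of Lemma \ref{lem:green} for $(E_k,\db)$, and let $S^0\colon\CC^N\to\ker\db$ be an isometry. We have $\db_\lambda=\db(1+\lambda G\phi^*)$ and $\|G\phi^*\|\le C\epsilon$. So for $|\lambda|\le(2C\epsilon)^{-1}$ the operator $\db_\lambda$ is surjective, and its kernel is the image of
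$$\widetilde S_\lambda=(1+\lambda G\phi^*)^{-1}S^0,\qquad\|\widetilde S_\lambda\|\le2 .$$
By \eqref{eq:local} and the Cauchy estimates in $\lambda$, the bounds \eqref{eq:close} hold for $\widetilde S_\lambda$. In the same way,
$$Q(\lambda)=\widetilde S_{-\lambda}^*\widetilde S_\lambda=\Id+O(\epsilon)\qquad\text{on the circle.}$$

Solve $R=-[(Q-\Id)(\Id+R)]_+$ by contraction in the H\"older algebra. Then $R=O(\epsilon)$, and $Q(\Id+R)$ has no positive Fourier modes. Therefore neither does
$$Q_0=(\Id+R(-\lambda))^*\,Q(\lambda)\,(\Id+R(\lambda)).$$
As $Q_0(\lambda)^*=Q_0(-\lambda)$, the matrix $Q_0$ is constant and hermitian. It equals $\Id+O(\epsilon)$. Put
$$S_\lambda=\widetilde S_\lambda(\Id+R(\lambda))Q_0^{-1/2}.$$
This satisfies \eqref{eq:close} and the first identity in \eqref{eq:dual}. The two sides of the second identity are projections with the same image $\ker\db_\lambda$ and the same kernel $(\ker\db_{-\lambda})^\perp$, so they are equal.

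The only choice made was $S^0$. Along a path we may take $\dot S^0=-G\alpha S^0$. Each step of the construction then has a tame derivative, and elliptic estimates on balls of radius $k^{-1/2}$ control the derivatives in $x$.
\end{proof}

\begin{lemma}\label{lem:regular}
The maps $S_\lambda(x)$ define a holomorphic disc $u_\lambda$ in $\Map$, and $u_0$ is regular. The disc lies in the chart of $u_0$, where it is a function $z(\lambda)$ with $z(0)=0$ and $\vertiii z=O(\epsilon)$.
\end{lemma}

\begin{proof}
Consider the jets
$$\mathsf j_{\pm1}=\bigl(S_{\pm1}(x),\,k^{-1/2}\partial_{\pm1}S_{\pm1}(x)\bigr),\qquad\mathsf j_0=\bigl(S_0(x),\,k^{-1/2}\partial S_0(x)\bigr).$$
By \eqref{eq:dual}, $\mathsf j_1\mathsf j_{-1}^*$ consists of derivatives of the kernel of $\Pi_1$ on the diagonal. In the holomorphic frame used in Lemma \ref{lem:poincare}, the main term of this kernel is $c(1-w\overline{w'})^{-2\tau}$. Hence $\mathsf j_1\mathsf j_{-1}^*=c\operatorname{diag}(1,\tau/k)$ up to a negligible error. By \eqref{eq:local} and \eqref{eq:close} it follows that
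$$\mathsf j_0\mathsf j_0^*=c\,(\Id+O(\epsilon)).$$

In particular $S_0(x)$ is surjective. The curvature $\ii\Lambda F$ of the Fubini-Study metric is $k$ times the Schur complement of the first block of $\mathsf j_0\mathsf j_0^*$, multiplied by the inverse of that block. So it equals $k(\Id+O(\epsilon))$, and $u_0$ is regular.

By \eqref{eq:close}, $b_\lambda=S_\lambda(x)|_\cU$ is invertible, with inverse of size $O(k^{-1/2})$. Thus $S_\lambda=b_\lambda q_{\eta_\lambda}$, where $\eta_\lambda=b_\lambda^{-1}S_\lambda|_\cS=O(\epsilon)$. As $\eta_\lambda$ has rank at most $r$, this bound also holds in the Hilbert--Schmidt norm. Now apply Lemma \ref{lem:chart}(1).
\end{proof}

The next proposition is the main step. When $m$ varies, we keep the chart fixed at that of $t=0$.

\begin{proposition}\label{prop:almost}
There is a holomorphic function $p(\lambda)$ on the disc, whose value $p(0)$ is the covector \eqref{eq:covector} defined by $\phi$, such that
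$$\lambda\,\partial_1\cK\bigl(z(\lambda),\overline{z(-\lambda)}\bigr)-p(\lambda)\qquad\text{and}\qquad c\int_XP(u_\lambda,u_{-\lambda})\,\omega-\Id$$
are negligible to first order.
\end{proposition}

\begin{proof}
We have $P(u_\lambda,u_{-\lambda})=S_{-\lambda}(x)^*B_\lambda^{-1}S_\lambda(x)$. So the claim about the integral follows from \eqref{eq:negl} and \eqref{eq:dual}.

For the other claim, fix a unit vector $\zeta\in H$. Let $S'_\lambda$ be the derivative at $s=0$ of $b_\lambda q_{\eta(z(\lambda)+s\zeta)}$. There is a unique $a_\lambda\in\Omega^{0,1}(\End E)$ with
$$\db_\lambda S'_\lambda+a_\lambda S_\lambda=0 .$$
Both $S'_\lambda$ and $a_\lambda$ are linear in $\zeta$ and holomorphic in $\lambda$. They are tame to first order, by Lemma \ref{lem:frame} and elliptic estimates for \eqref{eq:MC}. From the definition of $\cK$,
\begin{equation}\label{eq:dK}
\partial_1\cK(\zeta)=c\int_X\tr\bigl(S'_\lambda(x)S_{-\lambda}(x)^*B_\lambda^{-1}\bigr)\,\omega=\tr(S_{-\lambda}^*S'_\lambda)+\text{negligible}.
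\end{equation}

We compare $\Pi_\lambda$ with the projection $\Pi^0_\lambda=\widetilde S_\lambda(S^0)^*$ onto $\ker\db_\lambda$. Unlike $\Pi_\lambda$, this is holomorphic on the whole disc. Write $G^0_\lambda=G_{\Pi^0_\lambda}$. Then
$$S'_\lambda=S_\lambda\xi_\lambda-G^0_\lambda a_\lambda S_\lambda,\qquad\xi_\lambda=S_\lambda^{-1}\Pi^0_\lambda S'_\lambda,$$
and $\xi_\lambda$ is holomorphic on the disc. By \eqref{eq:dual} and Lemma \ref{lem:szego}(2),
\begin{align*}
\tr(S_{-\lambda}^*S'_\lambda)&=\tr\xi_\lambda-\Tr(\Pi_\lambda G^0_\lambda a_\lambda)\\
&=\tr\xi_\lambda+\frac1{2\pi\ii}\int_X\tr\bigl((\partial^{\Pi_\lambda}-\partial^{\Pi^0_\lambda})\wedge a_\lambda\bigr).
\end{align*}
By \eqref{eq:negl} we may replace $\partial^{\Pi_\lambda}$ by $\partial+\lambda^{-1}\phi$, with a negligible error. So we define
$$p(\lambda)(\zeta)=\lambda\tr\xi_\lambda+\frac1{2\pi\ii}\int_X\tr\Bigl(\bigl(\phi+\lambda(\partial-\partial^{\Pi^0_\lambda})\bigr)\wedge a_\lambda\Bigr).$$
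This is holomorphic on the disc, and at $\lambda=0$ it is \eqref{eq:covector}. The two errors we have made are integrals of a quantity from \eqref{eq:negl} against terms that are tame to first order. Hence they are negligible to first order.
\end{proof}

Put $\sigma=(z(0),p(0))$. It lies in $Z_k$ and represents $m$. Since $p(0)$ is the mean of $p$ over the circle, $\|p(0)\|_\infty=O(\epsilon)$. So $\sigma\in\cB(u_0)$. By Proposition \ref{prop:almost}, $z$ satisfies the contraction equation \eqref{eq:fixed} up to an error that is negligible to first order. Therefore
\begin{equation}\label{eq:shadow}
z_\sigma-z\ \text{ is negligible to first order,}\qquad\mu_\RR(\sigma)\ \text{ is negligible.}
\end{equation}

\subsection{Existence of balanced discs}

\begin{lemma}\label{lem:gap}
For trace-free hermitian $\xi$, we have $|Y_\xi(\sigma)|\ge e^{-2\epsilon k}\|\xi\|$.
\end{lemma}

\begin{proof}
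Assume $\|\xi\|=1$. Call a quantity \emph{small} if it is at most $k^C|Y_\xi(\sigma)|$ plus a negligible term. The element $\ii\xi$ of $\mathfrak u_N$ preserves the family of stationary discs. By Proposition \ref{prop:hk}, it moves the points $z_\sigma(\pm1)$ with small velocity. By \eqref{eq:shadow} the same is true of $u_{\pm1}$. This means that, pointwise on $X$,
$$S_{\pm1}\xi=f_\pm S_{\pm1}+e_\pm,\qquad e_\pm=S_{\pm1}\xi\,\bigl(1-P(u_{\pm1},u_{\mp1})\bigr),$$
where $e_\pm$ is small and $f_\pm\in C^\infty(\End E)$ is tame.

Consider the endomorphism
$$F(x)=S_1(x)\,\xi\,S_{-1}(x)^*=f_+B_1 .$$
Since $\db_{\pm1}S_{\pm1}=0$, and $D_{-1}$ is adjoint to $D_1$, we have
\begin{align*}
\db_1F&=S_1\xi\,(\partial_{-1}S_{-1})^*=f_+\db_1B_1+e_+(\partial_{-1}S_{-1})^*,\\
\partial_1F&=(\partial_1S_1)(S_{-1}\xi)^*=(\partial_1B_1)f_-^*+(\partial_1S_1)e_-^* .
\end{align*}
So $D_1F$ is small, by \eqref{eq:negl}. Also $\int_X\tr F\,\omega=\tr(\xi S_{-1}^*S_1)=\tr\xi=0$. Hence $\|F\|_{L^2}$ is at most $e^{\epsilon k}$ times a small quantity. Finally,
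$$\xi=S_{-1}^*S_1\xi=S_{-1}^*\bigl(FB_1^{-1}S_1+e_+\bigr).$$
It follows that $1\le k^Ce^{\epsilon k}|Y_\xi(\sigma)|+o(1)$, which proves the lemma.
\end{proof}

\begin{theorem}\label{thm:existence}
For large $k$ and every $m\in\cM_k$, there is a unique trace-free hermitian $\xi$ with $\|\xi\|\le e^{-3\epsilon k}$ such that the disc of $\widehat\sigma=\sigma e^\xi$ is balanced. It satisfies
\begin{equation}\label{eq:xi}
\|\xi\|\le e^{-(\delta_0-5\epsilon)k}.
\end{equation}
The map $m\mapsto[\widehat\sigma]$ is an open holomorphic embedding of $\cM_k$ in $\cZ_k\hq PU_N$, and it preserves the holomorphic symplectic forms.
\end{theorem}

\begin{proof}
In the chart, the vector fields $Y_\xi$ with $\|\xi\|=1$ are tame, and so are their derivatives. So for $\|\xi\|\le e^{-3\epsilon k}$ the point $\sigma e^\xi$ stays in $\cB(u_0)$. By Proposition \ref{prop:hk}(3), Lemma \ref{lem:gap} remains true at that point with an extra factor $1/2$. All these points lie in $Z_k$, so $\mu_\CC$ vanishes on them. By \eqref{eq:convex},
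$$\tr\bigl(\xi\,\mu_\RR(\sigma e^\xi)\bigr)\ge\tfrac12e^{-4\epsilon k}\|\xi\|^2-\|\mu_\RR(\sigma)\|\,\|\xi\| .$$
By \eqref{eq:shadow} this is positive when $\|\xi\|=e^{-(\delta_0-5\epsilon)k}$. This radius is less than $e^{-3\epsilon k}$. Brouwer's theorem gives a zero of $\mu_\RR$ satisfying \eqref{eq:xi}.

The set $\|\xi\|\le e^{-3\epsilon k}$ is a geodesic ball in $SL_N/SU_N$, so it is convex. Along a geodesic joining two of its points, the derivative \eqref{eq:convex} is strictly positive. Hence the zero is unique. It is also nondegenerate.

The point $\sigma$ is determined by $m$ up to $U_N$, and is locally a smooth function of $m$. So $[\widehat\sigma]$ is well defined and smooth. The group $PGL_N$ acts freely at $\widehat\sigma$, because stable Higgs bundles are simple. Near $[\widehat\sigma]$, the hyperk\"ahler quotient is identified as a holomorphic symplectic manifold with $\mu_\CC^{-1}(0)/PGL_N$ \cite{HKLR}, and hence with $(\cM,\Omega)$. Our map is a continuous section of this local isomorphism. It is therefore an open holomorphic embedding.
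\end{proof}

\section{Balanced Discs and the Hitchin Metric}

Let $g_k$ be the hyperk\"ahler metric that Theorem \ref{thm:existence} induces on $\cM_k$, and let $J_k$ be its complex structure at $\lambda=1$. The metrics $g$ and $g_k$ have the same $I$ and $\Omega$. So by \eqref{eq:gJ} it is enough to compare $J$ with $J_k$.

\begin{theorem}\label{thm:metric}
For large $k$ we have $(1-e^{-\delta k})g\le g_k\le(1+e^{-\delta k})g$ on $\cM_k$. On each compact subset of $\cM$, every derivative of $g_k-g$ is $O(e^{-\delta k})$.
\end{theorem}

\begin{proof}
Let $v\in T_m\cM$ with $|v|_g=1$, and let $v'=Jv$. Choose paths of solutions with these velocities. They give paths $\sigma_t$ and $\sigma'_t$ in $Z_k$ through $\sigma$, with tame velocities $\tilde v$ and $\tilde v'$. Write $J_\cZ$ for the complex structure $I_1$ of $\cZ_k$. We claim that
\begin{equation}\label{eq:claim}
\tilde v'-J_\cZ\tilde v=Y_{\xi_1}+J_\cZ Y_{\xi_2}+\text{negligible},
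\end{equation}
for some tame $\xi_1,\xi_2\in\mathfrak u_N$.

We have $\dot D_{\pm1}(v')=\pm\ii\,\dot D_{\pm1}(v)$. So differentiating $\db_{\pm1}S_{\pm1}=0$ shows that
$$\dot S_{\pm1}(v')\mp\ii\,\dot S_{\pm1}(v)=S_{\pm1}\xi_\pm$$
for tame matrices $\xi_\pm$. Differentiating $S_{-1}^*S_1=\Id$ gives $\xi_-=-\xi_+^*$. Hence $\xi_\pm=\xi_1\pm\ii\xi_2$ with $\xi_1,\xi_2\in\mathfrak u_N$.

Now consider the map $\sigma\mapsto(z_\sigma(1),z_\sigma(-1))$. It is $U_N$-equivariant, and its derivative takes $J_\cZ$ to $(\ii,-\ii)$. By \eqref{eq:shadow} and the identity just proved, this derivative takes
$$\tilde v'-J_\cZ\tilde v-Y_{\xi_1}-J_\cZ Y_{\xi_2}$$
to a negligible vector. Its inverse is bounded by Proposition \ref{prop:hk}(4), so \eqref{eq:claim} follows.

Next translate both paths by the fixed element $e^\xi$ of Theorem \ref{thm:existence}. The new paths lie in $Z_k$, pass through $\widehat\sigma$, and represent the same paths in $\cM$. In the chart, $J_\cZ$ and the vector fields $Y$ have tame derivatives. So by \eqref{eq:xi}, the relation \eqref{eq:claim} holds at $\widehat\sigma$ for the new velocities, with an error of length at most $e^{-(\delta_0-6\epsilon)k}$.

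Project orthogonally to the complement of the quaternionic span of the $PU_N$-orbit at $\widehat\sigma$. This complement is the tangent space of the hyperk\"ahler quotient. The projection commutes with $J_\cZ$, and it kills $Y_{\xi_1}+J_\cZ Y_{\xi_2}$. A vector tangent to $\mu_\CC^{-1}(0)$ differs from its projection by a vector tangent to the $GL_N$-orbit. Hence the two velocities project to $v$ and $Jv$. We conclude that
$$|Jv-J_kv|_{g_k}\le\kappa:=e^{-(\delta_0-6\epsilon)k}.$$
Applying \eqref{eq:gJ} to both metrics gives
$$\bigl||v|_{g_k}^2-1\bigr|=|\operatorname{Im}\Omega(v,J_kv-Jv)|\le\kappa\,|v|_{g_k}.$$
So $\bigl||v|_{g_k}^2-1\bigr|\le2\kappa$. Since $\delta_0-6\epsilon>\delta$, this proves the first statement.

On a coordinate ball of $\cM$, the $g_k$ are Ricci-flat K\"ahler metrics that are uniformly equivalent to the Euclidean metric. The interior estimates for such metrics (see \cite{SW}) bound all their derivatives on a smaller ball. Interpolating between these bounds and $|g_k-g|\le2\kappa$ proves the second statement.
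\end{proof}

\begin{remark}
If $\phi=0$, then $S_\lambda$ is constant and $\widehat\sigma$ lies on the zero section. So it is a balanced map in the sense of Wang, and on the moduli space of stable bundles $g_k$ restricts to the K\"ahler quotient of $\Omega^{\Map}$. In other words, this quotient metric extends to a hyperk\"ahler metric on $\cM_k$, and the extensions converge to Hitchin's metric. When $r$ and $d$ are coprime the moduli space of stable bundles is compact, so the convergence is uniform on all of it.
\end{remark}

\section{Balanced Discs and Flat Connections}

Let $\widehat u_\lambda$ be the balanced disc of $m\in\cM_k$, represented by surjections $q_\lambda$. For $|\lambda|=1$ define a kernel on $\widehat u_\lambda^*\cU$ by
\begin{equation}\label{eq:hatPi}
\widehat\Pi_\lambda(y,x)=c\,q_\lambda(y)\,q_{-\lambda}(x)^*\bigl(q_\lambda(x)q_{-\lambda}(x)^*\bigr)^{-1}.
\end{equation}

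\begin{theorem}\label{thm:flat}
The operator $\widehat\Pi_\lambda$ is a projection onto $H^0(\widehat u_\lambda^*\cU)$. Let $\nabla_{k,\lambda}$ be the connection that $\nabla^{\widehat\Pi_\lambda}$ induces on $\widehat u_\lambda^*\cU\otimes K_X^{-k}\simeq E$. Then
$$\ii F_{\nabla_{k,\lambda}}=\frac{2\pi d}{rV}\,\omega\,\Id_E .$$
The gauge class of $\nabla_{k,\lambda}$ depends holomorphically on $m$, for the complex structure $I_\lambda$ of $g_k$. In a suitable gauge, $\sup_X|\nabla_{k,\lambda}-D_\lambda|\le e^{-\delta k}$.
\end{theorem}

\begin{proof}
Choose the representatives $q_\lambda=b_\lambda q_{\eta(z_{\widehat\sigma}(\lambda))}$, with $b_\lambda$ as in Lemma \ref{lem:regular}. By \eqref{eq:shadow}, \eqref{eq:xi} and elliptic estimates for \eqref{eq:MC},
\begin{equation}\label{eq:qS}
q_\lambda-S_\lambda=O\bigl(e^{-(\delta_0-6\epsilon)k}\bigr)\qquad\text{in every }C^j(X).
\end{equation}
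So the holomorphic structure defined by $q_\lambda$ is exponentially close to $\db_\lambda$. The latter has a tame right inverse. Hence $H^1(\widehat u_\lambda^*\cU)=0$ and $h^0(\widehat u_\lambda^*\cU)=N$.

For $s\in\CC^N$ the balanced condition gives
$$\widehat\Pi_\lambda(q_\lambda s)=q_\lambda\Bigl(c\int_XP(\widehat u_\lambda,\widehat u_{-\lambda})\,\omega\Bigr)s=q_\lambda s .$$
It also shows that $s\mapsto q_\lambda s$ is injective. So $\widehat\Pi_\lambda$ is a projection onto $H^0(\widehat u_\lambda^*\cU)$.

By \eqref{eq:hatPi}, $\widehat\Pi_\lambda(x,x)=c\,\Id$ exactly. Lemma \ref{lem:szego}(1) therefore gives
$$\ii F_{\nabla^{\widehat\Pi_\lambda}}=(2\pi c+\tfrac12)\,\omega\,\Id=\tau\omega\,\Id .$$
Removing the factor $K_X^k$ gives the stated curvature.

The same construction applies to every nearby point of $\{M_\lambda=0\}\subset\cZ_k$, for this one value of $\lambda$. It depends holomorphically on the pair $(u_\lambda,\overline{u_{-\lambda}})$, and so it is $I_\lambda$-holomorphic by Proposition \ref{prop:hk}(4). It is invariant under $U_N$. With the complex structure $I_\lambda$, the hyperk\"ahler quotient is locally the quotient of $\{M_\lambda=0\}$ by the complexified action. This proves the holomorphic dependence.

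Finally, by \eqref{eq:qS}, \eqref{eq:dual} and \eqref{eq:negl}, the kernels of $\widehat\Pi_\lambda$ and $\Pi_\lambda$ differ by $O(e^{-(\delta_0-7\epsilon)k})$ in every $C^j$. So do the corresponding $\db$-operators. Use \eqref{eq:parametrix} on balls of radius comparable to $k^{-1/2}$. There the holomorphic frames and the operators involved are tame, and depend on $(\db,\Pi)$ with tame Lipschitz constants. It follows that
$$\nabla^{\widehat\Pi_\lambda}-\nabla^{\Pi_\lambda}=O\bigl(e^{-(\delta_0-8\epsilon)k}\bigr).$$
By \eqref{eq:negl}, $\nabla^{\Pi_\lambda}-D_\lambda$ is negligible. As $\delta_0-8\epsilon>\delta$, the theorem follows.
\end{proof}

\end{document}
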